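\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{\bf Theorem}
\newtheorem{Proposition}[Theorem]{\bf Proposition}
\newtheorem{Lemma}[Theorem]{\bf Lemma}
\newtheorem{Corollary}[Theorem]{\bf Corollary}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\k{{\bf k}}
\def\hP{\widehat{\Pi}}
\def\hZ{\widehat{\Z}}
\def\ol{\overline}
\def\tr{{\rm tr}}

\begin{document}

\title{Planar algebras and the classification of Heegaard diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kodiyalam and Sunder attached a number to a planar algebra and a Heegaard
diagram, and identified it with Kuperberg's invariant when the planar algebra
comes from a semisimple and cosemisimple Hopf algebra. We determine what these
numbers measure without that hypothesis. Those given by irreducible subfactor
planar algebras of finite depth form a complete invariant of the diagram up to
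isotopy, stabilisation and slides of the lower circles. In particular they
determine the oriented 3-manifold. In characteristic zero, the Hopf algebra
case is the only one in which the number depends on the manifold alone.
The last section proves a rigidity theorem for handlebodies on which the
completeness rests.
\end{abstract}

\maketitle

\section{Introduction}

We first fix conventions. The ground field $\k$ is algebraically closed, and
planar algebras are the shaded ones of \cite{Jns}. Call a planar algebra $P$
{\em admissible} if it is connected, spherical and non-degenerate, with non-zero
modulus $\delta$ and finite-dimensional spaces $P_k$. It is {\em irreducible}
if $\dim P_1=1$. Subfactor planar algebras are admissible. So is the planar
algebra $P(H)$ of a semisimple and cosemisimple Hopf algebra $H$, for either
choice of $\delta=\sqrt{\dim H}$; see \cite{KdySnd2}. All 3-manifolds are
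oriented, and homeomorphisms of them, and of surfaces in their boundaries,
preserve orientation. When a finite set of base points has been chosen,
$\Pi(Y)$ is the fundamental groupoid of $Y$ on the base points lying in $Y$,
with paths composed from left to right. A hat denotes profinite completion
(for a groupoid, completion of its vertex groups), and a bar denotes closure
in such a completion.

In \cite{KdySnd1}, Kodiyalam and Sunder define a number $\tau^P(D)$ for every
admissible $P$ and every Heegaard diagram $D$. Their main theorem is that
$\tau^{P(H)}(D)$ is Kuperberg's invariant \cite{Kpr1} of the manifold presented
by $D$. Later, Costantino, Geer, Patureau-Mirand and Turaev \cite{CstGerPtrTrv}
developed a similar evaluation for pivotal categories. By putting special
labels on the upper circles they obtain 3-manifold invariants, among them
Kuperberg's and those of Turaev and Viro. The latter include Kuperberg's
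semisimple invariants \cite{BrrWst}, and are not complete: Funar \cite{Fnr}
found non-homeomorphic torus bundles on which they agree for every spherical
fusion category.

Here we keep the construction of \cite{KdySnd1} and drop the Hopf algebra.
For irreducible $P$, the numbers survive every Reidemeister--Singer move except
the slide of an upper circle, and we show that they lose no other information.

\begin{Theorem}\label{main}
The following conditions on Heegaard diagrams $D,D'$ are equivalent.
\begin{itemize}
\item[(a)] They are related by homeomorphisms, isotopies of the two systems of
circles, slides of lower circles over one another, and stabilisations and
their inverses.
\item[(b)] $\tau^P(D)=\tau^P(D')$ for every irreducible admissible $P$ over
every $\k$.
\item[(c)] $\tau^P(D)=\tau^P(D')$ for every irreducible subfactor planar
algebra $P$ of finite depth.
\end{itemize}
In particular, (c) implies that $D$ and $D'$ present the same oriented manifold.
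The conditions remain equivalent if stabilisations are omitted from (a) and the
word `irreducible' from (b) and (c).
\end{Theorem}

The second result, which is much easier, is the converse of the theorem of
\cite{KdySnd1}.

\begin{Theorem}\label{converse}
Let $P$ be admissible over a field of characteristic zero. Then $\tau^P(D)$
depends only on the manifold presented by $D$ if and only if $P\cong P(H)$ for
a semisimple and cosemisimple Hopf algebra $H$. In characteristic $3$ the
`only if' statement is false.
\end{Theorem}

To get a manifold invariant from a general $P$, one must therefore select
diagrams. A closed connected 3-manifold $M$ has, up to homeomorphism, finitely
many diagrams minimising the genus plus the number of crossings. For $P$ over
$\C$, let $\tau^P(M)$ be the mean of $\tau^P(D)$ over these. It is an invariant
by definition, and it is Kuperberg's invariant when $P=P(H)$.

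\begin{Corollary}\label{manifolds}
Closed connected oriented 3-manifolds $M,M'$ are homeomorphic if and only if
$\tau^P(M)=\tau^P(M')$ for all irreducible subfactor planar algebras $P$ of
finite depth.
\end{Corollary}

In \S2 we recall the construction, prove its invariance properties, and settle
Theorem \ref{converse} in characteristic zero. In \S3 we compute $\tau^P$ for
some planar algebras made from finite groups, and give the example in
characteristic 3. Theorem \ref{main} and its corollary are proved in \S4.
That proof uses \S5, which depends on none of \S\S2--4 and shows that a
handlebody with a suitable system of annuli on its boundary is determined by
profinite data.

The nearest relatives of this last result known to us are the profinite
rigidity theorems for commutators and surface words
\cite{HnnMrPdr,Wlt}, for simple closed curves \cite{WngXu}, and for lattices in
$PSL(2,\C)$ \cite{Xu}. We do not use them. Our tools are the product theorem of
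Ribes and Zalesskii and the characteristic submanifold.

\section{Heegaard diagrams and their values}

A Heegaard diagram $D$ consists of a closed connected oriented surface $\Sigma$
of genus $g$ and two transverse systems of disjoint circles, the upper circles
$U^1,\dots,U^g$ and the lower circles $L_1,\dots,L_g$, each system having
connected complement. Let $V$ be the handlebody with oriented boundary $\Sigma$
in which the lower circles bound discs. Thicken the upper circles to thin black
annuli, called {\em bands}. Let $B$ be their union and $W$ the closure of
$\Sigma\setminus B$, a white sphere with $2g$ holes.

Any two systems of $g$ discs cutting $V$ into a ball are related by isotopies
and slides; see \cite[\S2.2]{Kpr2}. Hence two diagrams are related by
homeomorphisms, isotopies and lower slides exactly when their pairs $(V,B)$ are
homeomorphic.

Let $P$ be admissible, with normalised picture traces $\tr_k$. The form
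$\langle a,b\rangle=\delta^k\tr_k(ab)$ on $P_k$ is the value of the spherical
network obtained by joining two $k$-boxes. Let $\{f_j\},\{f^j\}$ be dual bases
for it. Cutting $V$ along the lower discs gives a ball whose boundary carries a
network with $g$ pairs of boxes. Mark matching white points on the two boxes of
each pair, insert $\sum_j f_j\otimes f^j$ in the pair, and evaluate. The result
is the number $\tau^P(D)$ of \cite[\S3]{KdySnd1}, where it is shown to be
independent of the marked points. The powers of $\delta$ used there have been
absorbed in our form.

As an example, let $D_n$ be the following diagram of genus $n\geq1$. Take a
solid torus with a meridian as lower circle and $n$ parallel longitudes as
upper circles. Join the $n$ white annuli in a chain by $n-1$ one-handles, whose
belt circles are the other lower circles. This diagram presents the connected
sum of $n-1$ copies of $S^2\times S^1$, and
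\begin{equation}\label{dn}
\tau^P(D_n)=\sum_j\langle f_j,f^j\rangle=(\dim P_n)1_\k .
\end{equation}

The next statement is a planar algebra version of
\cite[Theorem 2.1]{CstGerPtrTrv}.

\begin{Proposition}\label{invariance}
The number $\tau^P(D)$ depends only on the homeomorphism type of $(V,B)$. It is
multiplicative under connected sums of diagrams, and a stabilisation multiplies
it by $\dim P_1$.
\end{Proposition}

\begin{proof}
The prescription makes sense for any system of disjoint discs, transverse to
the upper circles, that cuts $V$ into balls: multiply the values of the
resulting spheres and sum over the dual bases. A disc with different balls on
its two sides can be deleted without changing the result, because
$\sum_j\langle a,f_j\rangle\langle f^j,b\rangle=\langle a,b\rangle$.
A lower slide consists of inserting such a disc and then deleting another. So
does the replacement of a disc by a disjoint parallel one, and any isotopy can
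be achieved by such replacements. This proves the first assertion. The network
of a connected sum is a disjoint union of networks, and stabilisation is
connected sum with $D_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse} in characteristic zero]
The `if' part is the theorem of \cite{KdySnd1}. Suppose conversely that
$\tau^P$ is a manifold invariant. The diagrams $D_1$ and $D_1\#D_1$ present the
same manifold, as do $D_3$ and $D_2\#D_2$. Since $P_1\neq0$, equation
(\ref{dn}) gives
\[ \dim P_1=1,\qquad \dim P_3=(\dim P_2)^2 . \]
Let $e_2\in P_3$ be the Jones projection. By irreducibility
$e_2ae_2=\tr_2(a)e_2$ for $a\in P_2$, and so
\[ \tr_3(ae_2b\cdot ce_2d)=\delta^{-2}\tr_2(bc)\tr_2(da)\qquad(a,b,c,d\in P_2). \]
As $\tr_2$ is non-degenerate, the map $a\otimes b\mapsto ae_2b$ is injective.
Thus $P_3=P_2e_2P_2$, that is, $P$ has depth two. By the main result of
\cite{KdySnd2}, every irreducible admissible planar algebra of depth two is
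isomorphic to some $P(H)$.
\end{proof}

\section{A finite group construction}

Let $D$ have genus $g\geq1$. Choose one base point on each circle of
$\partial W$. For a base point $x$, let $u_x$ be the loop round its circle,
oriented as the boundary of $W$. Let $x^\dagger$ be the other base point of its
band, and $t_x$ an arc across the band from $x$ to $x^\dagger$, chosen so that
$t_{x^\dagger}=t_x^{-1}$. Then
\begin{equation}\label{band}
t_xu_{x^\dagger}t_x^{-1}=u_x^{-1}.
\end{equation}
Let $\Gamma$ be the fundamental group of $V$ with all the base points
identified. It is free of rank $3g-1$, and a homomorphism out of $\Gamma$ is the
same thing as a functor from $\Pi(V)$ to a group. Let $\Gamma_+$ and $\Gamma_-$
be the subgroups generated by the paths in $W$ and in $B$ respectively.
Together they generate $\Gamma$. Put
\[ \Gamma_0=\Gamma_+\cap\Gamma_-,\qquad e=\prod_x u_x\in\Gamma_0 . \]
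Only the class of $e$ in the abelianisation of $\Gamma_0$ will matter.

\begin{Proposition}\label{formula}
Let $G_+,G_-$ be subgroups of a finite group $G$, let $G_0=G_+\cap G_-$, and let
$\chi:G_0\to\C^\times$ be a homomorphism. There is an irreducible subfactor
planar algebra $P$ of finite depth such that, for every diagram $D$ of genus
$g\geq1$,
\begin{equation}\label{count}
\tau^P(D)=|G_+|^{1-g}\,|G_0|^{-2g}\sum_\rho\chi(\rho(e)),
\end{equation}
the sum being over the homomorphisms $\rho:\Gamma\to G$ with
$\rho(\Gamma_\pm)\subset G_\pm$.
\end{Proposition}

These planar algebras are variants of the group-type examples of Bisch and
Haagerup \cite{BscHgr}.

\begin{proof}
Put $\Omega_\pm=G/G_\pm$. The finite-dimensional $G$-equivariant Hilbert bundles
on $(\Omega_+\sqcup\Omega_-)^2$ form a unitary multifusion category under
$(E\otimes E')_{ac}=\bigoplus_bE_{ab}\otimes E'_{bc}$. Let $E$ be the line
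bundle supported on the orbit of the point
$(G_+,G_-)\in\Omega_+\times\Omega_-$, with the stabiliser $G_0$ acting on the
fibre by $\chi$. By the standard correspondence (see \cite{Pnn}), $E$ generates a
subfactor planar algebra with $P_k={\rm Hom}(1,A^{\otimes k})$, where
$A=E\otimes E^*$. It is irreducible since $E$ is simple, and of finite depth
since there are finitely many simple objects.

Orient the upper circles. A band is then a single string labelled $A$ in the
fusion category of bundles on $\Omega_+^2$. Fibrewise duality gives the simple
objects of this category positive dimensions, so it is the spherical structure
used in $P$. Consequently a spherical network is evaluated by labelling its
white regions with points of $\Omega_+$, contracting tensors along the bands,
summing over the labellings, and dividing by $|\Omega_+|$. The space $P_k$
consists of the $G$-invariants in
$\bigoplus A_{a_1a_2}\otimes\cdots\otimes A_{a_ka_1}$ (in $\C^{\Omega_+}$ if
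$k=0$). If $\{v_j\}$ is a basis of this direct sum and $\{v^j\}$ the dual basis,
the tensor to be inserted in a pair of boxes is therefore
\[ \frac{|\Omega_+|}{|G|}\sum_{s\in G}\sum_j sv_j\otimes v^j
 =\frac1{|G_+|}\sum_{s\in G}\sum_j sv_j\otimes v^j . \]

A choice of $s$ for each lower disc defines a flat $G$-bundle on $V$,
trivialised over the cut-open ball. A labelling contributes only if it matches
across the discs, that is, if it is a flat section over $W$ of the associated
$\Omega_+$-bundle. A band with labels $a,b$ on its two sides then contributes
the trace of its holonomy on
$A_{ab}=\bigoplus_{c\in\Omega_-}E_{ac}\otimes(E_{bc})^*$. This trace is a sum
over the flat sections $c$ of the $\Omega_-$-bundle over the band for which
$(a,c)$ and $(b,c)$ lie in the support of $E$. The summand is the product of the
holonomies of $E$ along the two edges of the band, both oriented as the boundary
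of $W$. (The opposite convention for holonomy inverts all these factors; in
that case start from $\chi^{-1}$.)

Thus $\tau^P(D)$ is $|\Omega_+|^{-1}|G_+|^{-g}$ times a weighted count of
bundles with sections over $W$ and $B$. At each base point there are $|G_0|$
frames in which the two sections take the value $(G_+,G_-)$. A choice of such
frames turns the holonomy into a homomorphism $\rho$ as in the statement, and
the weight into $\chi(\rho(e))$. Every such $\rho$ arises $|G|$ times, once for
each trivialisation over the ball. The resulting constant is
$|\Omega_+|^{-1}|G_+|^{-g}|G|\,|G_0|^{-2g}$, which is that of (\ref{count}).
\end{proof}

We can now finish the proof of Theorem \ref{converse}. Let $G=G_+$ be the affine
group of $\F_8$, of order 56. Let $G_-$ be the stabiliser of $0$, of order 7,
and let $\chi=1$. Then $P$ consists of the $G$-invariants in the spin planar
algebra \cite{Jns} on $\F_8$, and $P_k$ has a basis indexed by the orbits of $G$
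on $\F_8^k$. The structure constants and dual bases are defined over
$\Z[1/14,2^{1/4}]$. So $P$ reduces to an irreducible admissible planar algebra
in characteristic 3, and (\ref{count}) reduces with it.

The Frobenius automorphism of $\F_8$ has order 3 and permutes the homomorphisms
$\rho$. Its fixed subgroups in $G$ and $G_-$ are $\Z/2$ and $1$. Killing
$\Gamma_-$ in $\Gamma$ gives the free product of $\pi_1M$ with a free group of
rank $g-1$, where $M$ is the manifold presented by $D$. Counting fixed points,
we find
\[ \tau^P(D)\equiv 56^{1-g}\,7^{-2g}\,2^{g-1}|{\rm Hom}(\pi_1M,\Z/2)|
 \equiv|{\rm Hom}(\pi_1M,\Z/2)|\pmod 3 . \]
This is a manifold invariant. But $\dim P_2=2$ and $\dim P_3=10$, whereas every
$P(H)$ has $\dim P_3=(\dim P_2)^2$. \qed

\section{Recovery of the diagram}

In both versions of Theorem \ref{main}, Proposition \ref{invariance} shows that
(a) implies (b), and (b) clearly implies (c). Assume (c). In the first version
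we may stabilise until $D$ and $D'$ have the same genus. In the second the
genera are already equal, because the tensor planar algebra of $\C^2$, which has
finite depth, gives $\tau^P(D)=4^g$. The case $g=0$ is trivial. It remains to
show that if $D,D'$ have the same genus $g\geq1$ and all the numbers
(\ref{count}) agree, then $(V,B)$ and $(V',B')$ are homeomorphic. Primes will
always refer to $D'$.

\medskip\noindent{\em Step 1: a profinite isomorphism.}
This is a standard counting argument; compare \cite{HnnMrPdr}. Given $G,G_\pm$
and $a\in G_0^{\rm ab}$, consider the number of $\rho$ with
$\rho(\Gamma_\pm)\subset G_\pm$ for which $\rho(e)$ has class $a$. By Fourier
inversion in $\chi$, it is the same for $D$ and $D'$. Sort these homomorphisms
by the subgroups $\rho(\Gamma_\pm)$ and by the class of $\rho(e)$ in the
abelianisation of their intersection. Induction on $|G_+|+|G_-|$ shows that the
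numbers still agree if we require $\rho(\Gamma_\pm)=G_\pm$.

Apply this to each finite quotient $G$ of $\Gamma$, with $G_\pm$ the images of
$\Gamma_\pm$ and $a$ the class of $e$. The corresponding homomorphisms
$\Gamma'\to G$ form an inverse system of non-empty finite sets. A point of the
limit is a surjection $\phi:\widehat{\Gamma'}\to\widehat\Gamma$ taking
$\ol{\Gamma'_\pm}$ onto $\ol{\Gamma_\pm}$. It is an isomorphism, since both
groups are free profinite of rank $3g-1$. By Lemma \ref{closure}(b),
$\ol{\Gamma_0}=\ol{\Gamma_+}\cap\ol{\Gamma_-}$, which is the inverse limit of
the groups $G_0$. Profinite abelianisation commutes with such limits. Hence
\begin{equation}\label{iso}
\phi(\ol{\Gamma'_0})=\ol{\Gamma_0},\qquad
[\phi(e')]=[e]\ \mbox{ in }\ \ol{\Gamma_0}^{\,\rm ab}.
\end{equation}

\medskip\noindent{\em Step 2: compression.}
Using the loop theorem, cut $V$ along discs whose boundaries are essential in
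the white surface, for as long as this is possible. Each cut divides a planar
white region into two, both with non-empty boundary, so the process stops. We
get a union of handlebodies $V_c$ with the same bands, whose white surface $W_c$
has planar $\pi_1$-injective components. We recover $V$ by attaching one-handles
to $W_c$. These are the edges of a tree whose vertices are the components of
$W_c$.

Sliding the feet of the handles within the white surface turns any such tree
into the star at a chosen vertex. Therefore $(V_c,B)$ determines $(V,B)$, and it
is enough to prove that $(V'_c,B')$ and $(V_c,B)$ are homeomorphic.

There are three kinds of band.
\begin{itemize}
\item A band is {\em trivial} if $u_x=1$ in $\Pi(V_c)$. Both adjacent regions
are then discs, so its component of $V_c$ is a ball with one band.
\item A band is {\em cancelling} if $t_x\in\Pi(W_c)$. By (\ref{band}), two
boundary circles of one region are then homotopic in it, so that region is an
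annulus. The component is a solid torus with one band, and $u_x$ generates its
fundamental group.
\item The other bands, and their base points, are {\em ordinary}. The components
containing them form a banded handlebody $(V_o,B_o)$ in the sense of \S5, with
white surface $W_o$.
\end{itemize}
The components of each of the first two kinds are all homeomorphic. Let $d,s,n$
be the numbers of bands of the three kinds, so that $g=d+s+n$.

\medskip\noindent{\em Step 3: recognition of the bands.}
Each element of $\Gamma$ is uniquely a product of non-identity arrows of
$\Pi(V)$ in which no two neighbours are composable; see \cite[Chapter 8]{Brw}.
It lies in $\Gamma_+$ (or $\Gamma_-$) exactly when all these arrows are
represented by paths in $W$ (or $B$). Now $\Pi(V)$ is obtained from $\Pi(V_c)$
by freely adjoining the cores of the handles, and the image of $\Pi(W)$ is
generated by $\Pi(W_c)$ and these cores. So an arrow $u_x^it_x$ is represented
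in $W$ only if its band is cancelling.

Choose one base point $x$ in each band. It follows that $\Gamma_-$ is free on
the $t_x$ and the non-trivial $u_x$. It also follows that $\Gamma_0$ is free on
$u_x,t_x$ for the cancelling bands, together with $u_x$ and
$t_x^{-1}u_xt_x=u_{x^\dagger}^{-1}$ for the ordinary ones. Thus $\Gamma_0$ has
rank $2s+2n$. The classes $[u_x]$ of all the $2n$ ordinary base points form part
of a basis of $\Gamma_0^{\rm ab}$, and their sum is $[e]$.

Consider the Stallings graph \cite{Stl} of $\Gamma_0$ in $\Gamma_-$. Apart from
the loops at its base vertex, it has for each ordinary band one more vertex,
which carries a loop $u_x$ and is joined to the base vertex by an edge $t_x$.
Off the diagonal, the fibre product of this graph with itself consists of
isolated vertices and $2n$ loops. Hence the double cosets
$\Gamma_0\gamma\Gamma_0\neq\Gamma_0$ in $\Gamma_-$ with
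$\Gamma_0\cap\gamma\Gamma_0\gamma^{-1}\neq1$ are the $2n$ distinct double cosets
$\Gamma_0t_x\Gamma_0$, with $x$ any ordinary base point, and
\[ \Gamma_0\cap t_x\Gamma_0t_x^{-1}=\langle u_x\rangle . \]
The same statements hold for the closures, by Lemma \ref{closure}(b),(c) and
the fact, recalled in \S5, that these double cosets are closed.

It follows that $n=n'$. The rank of $\ol{\Gamma_0}$ then gives $s=s'$, and the
genus gives $d=d'$. Moreover there are a bijection $x'\mapsto x$ of ordinary
base points, commuting with $\dagger$, and elements $m_x\in\ol{\Gamma_0}$ with
\[ \phi(t_{x'})=m_xt_xm_{x^\dagger}^{-1}. \]
(Choose $m_x,m_{x^\dagger}$ for one point $x$ of each band; the equation for
$x^\dagger$ follows by inversion.) Comparing the intersections gives
$\phi(u_{x'})=m_xu_x^{\mu_x}m_x^{-1}$ with $\mu_x\in\hZ$. By (\ref{iso}), every
$\mu_x$ equals 1.

\medskip\noindent{\em Step 4: recognition of the regions.}
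If $n=0$ we are done. Otherwise let $C$ be the cone on the set of all base
points. The arrows of $\Pi(V\cup C)$ between any two base points form a copy of
$\Gamma$. Keeping only the ordinary base points as objects, define
\[ \psi:\hP(V'\cup C')\to\hP(V\cup C),\qquad
 \psi(\gamma)=m_x^{-1}\phi(\gamma)m_y\quad\mbox{for }\gamma:x'\to y' . \]
This isomorphism sends $t_{x'}$ to $t_x$ and $u_{x'}$ to $u_x$. Let $Y$ be the
union of $W_c$, the cores of the handles and $C$. Its fundamental group is
$\Gamma_+$, so $\psi$ takes $\hP(Y')$ onto $\hP(Y)$. The components of $W_c$
outside $W_o$ are discs and annuli, so Lemma \ref{surface} applies and shows
that $\psi$ takes $\hP(W'_o)$ onto $\hP(W_o)$.

The groupoid $\Pi(V_o)$ embeds in $\Pi(V\cup C)$ and is generated by $\Pi(W_o)$
and the $t_x$. Hence $\psi$ restricts to an equivalence of banded handlebodies.
By Theorem \ref{rigid}, $(V'_o,B'_o)$ and $(V_o,B_o)$ are homeomorphic. Since
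$d=d'$ and $s=s'$, Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{manifolds}]
The irreducible subfactor planar algebras of finite depth form a monoid under
tensor product, and $P\mapsto\tau^P(D)$ is a unital multiplicative function on
it. By Dedekind's lemma, distinct functions of this kind are linearly
independent. If the means for $M$ and $M'$ agree, then some diagram of $M$ and
some diagram of $M'$ give the same function, and Theorem \ref{main} applies.
\end{proof}

\section{On handlebodies and free profinite groups}

In this section $V$ is a finite disjoint union of handlebodies, and
$B\subset\partial V$ is a finite union of disjoint annuli, or bands, meeting
every component. The components of the closure $W$ of $\partial V\setminus B$
are the {\em regions}. We call $(V,B)$ a {\em banded handlebody} if every region
is planar, is $\pi_1$-injective in $V$, and is not a disc. Each circle of
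$\partial W$ has one base point $x$, with a loop $u_x$ oriented as the boundary
of $W$. In each band we fix an arc joining its two base points, and write $t_x$
for this arc traversed from $x$.

An {\em equivalence} from $(V',B')$ to $(V,B)$ is a continuous isomorphism
$\phi:\hP(V')\to\hP(V)$, written $x'\mapsto x$ on objects, such that
\[ \phi(u_{x'})=u_x,\qquad \phi(t_{x'})=t_x,\qquad \phi(\hP(W'))=\hP(W). \]
It matches each region $R'$ with a region $R$. Our aim is the following.

\begin{Theorem}\label{rigid}
Given an equivalence of banded handlebodies, there is a homeomorphism
$(V',B')\to(V,B)$ taking each base point $x'$ to $x$.
\end{Theorem}

We begin with free groups. Let $F$ be a finitely generated free group with
Cayley tree $T$. Let $K_1,\dots,K_m$ be finitely generated subgroups and
$t_1,\dots,t_m$ elements of $F$. By M. Hall's theorem \cite{Hll}, each $K_j$ is
closed in the profinite topology of $F$, and $\ol{K_j}=\widehat{K_j}$. By the
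theorem of Ribes and Zalesskii \cite{RbsZls}, the product $K_1\cdots K_m$ is
closed too. We also use that $\widehat F$ is torsion-free. The consequences in
the next lemma are essentially known, but we prove them in the form needed.

\begin{Lemma}\label{closure}
(a) Every solution of $w_1t_1\cdots w_mt_m=1$ with $w_j\in\ol{K_j}$ is a limit
of solutions with $w_j\in K_j$.

(b) $\ol{K_1}\cap\ol{K_2}=\ol{K_1\cap K_2}$.

(c) If $\gamma\in\widehat F$ and $\ol{K_1}\cap\gamma\ol{K_2}\gamma^{-1}\neq1$,
then $\gamma\in\ol{K_1}\,F\,\ol{K_2}$.
\end{Lemma}

\begin{proof}
(a) Let $N$ be normal of finite index in $F$, and choose $k_j\in K_j$ congruent
to $w_j$ modulo $\ol N$. The set $\prod_jk_j(K_j\cap N)t_j$ is a translate of a
product of finitely generated subgroups, and has 1 in its closure. So it
contains 1.

(b) Apply (a) to the equation $w_1w_2=1$.

(c) The convex hull $T_i$ of $K_i$ in $T$ has vertex set $K_iS_i$ with $S_i$
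finite. Suppose that $\gamma\notin\ol{K_1}S_1S_2^{-1}\ol{K_2}$, and choose a
finite quotient $F/N$ in which this remains true. Write $\gamma=\nu f$ with
$\nu\in\ol N$ and $f\in F$. Then $T_1$ and $fT_2$ have disjoint images in the
finite graph $N\backslash T$. Retract this graph onto the first image, sending
the second to a point. The induced endomorphism of $\ol N$ fixes
$\ol{K_1\cap N}$ and kills $\ol{fK_2f^{-1}\cap N}$, and so kills the conjugate
of the latter by $\nu$. Hence $\ol{K_1}\cap\gamma\ol{K_2}\gamma^{-1}$ meets
$\ol N$ trivially. It is therefore finite, and so trivial.
\end{proof}

\begin{Lemma}\label{polygon}
There are a finite set $Z\subset K_1$ and an integer $l$ with the following
property. Suppose that $v_1t_1\cdots v_mt_m=1$ with $v_j\in K_j$, and put
$g_j=v_1t_1\cdots v_{j-1}t_{j-1}$. If $K_1\cap g_jK_jg_j^{-1}$ is cyclic
(possibly trivial) for $2\leq j\leq m$, then $v_1$ is a product of $l$ powers of
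elements of $Z$.
\end{Lemma}

\begin{proof}
We may assume $m\geq2$. Let $T_j$ now be the convex hull of $K_j\cup K_jt_j$,
and let $\Theta_j=K_j\backslash T_j$, a finite graph. The subtree $g_jT_j$
contains $g_j$ and $g_{j+1}$, where $g_{m+1}=1$. So the union of these subtrees
for $j\geq2$ is connected and contains $1$ and $v_1t_1$. The geodesic
$[1,v_1t_1]$, which lies in $T_1$, is thus a concatenation of at most $m-1$
segments, each lying in some $T_1\cap g_jT_j$.

Such a segment projects to a path in a component of the fibre product of
$\Theta_1$ and $\Theta_j$ over $F\backslash T$. The fundamental group of this
component is $K_1\cap g_jK_jg_j^{-1}$, which is cyclic. There are finitely many
components, each finite. So the path is homotopic to $pz^iq$, where the paths
$p,q$ and the loop $z$ come from a finite list independent of the solution.
Project to $\Theta_1$, and append the image of $[v_1t_1,v_1]$, which does not
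depend on $v_1$. This gives the loop representing $v_1$. Joining the vertices of
$\Theta_1$ to its base vertex by fixed paths finishes the proof.
\end{proof}

The next lemma uses Baumslag's `big powers' argument \cite{Bms}: if
$z_1,\dots,z_m\in F$ are non-trivial and no two neighbours commute, then the
length of $z_1^{n_1}\cdots z_m^{n_m}$ tends to infinity with $\min|n_j|$.

\begin{Lemma}\label{retract}
Let $\Lambda$ be a finitely generated additive subgroup of $\hZ$ containing $1$.
The abstract subgroup of $\widehat F$ generated by the $z^a$, for $z\in F$ and
$a\in\Lambda$, has a retraction onto $F$ sending each $z^a$ to an integer power
of $z$.
\end{Lemma}

\begin{proof}
Since $\hZ/\Z$ is torsion-free, there is a homomorphism $r:\Lambda\to\Z$ with
$r(1)=1$. We must show that a relation $\prod z_j^{a_j}=1$ remains true when
$r$ is applied to its exponents. Move the factors belonging to $F$ to the right,
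conjugating the others. Whenever two neighbouring $z_j$ commute, write them as
powers of one element and merge the factors. These operations change neither
the product nor its value after applying $r$. Repeating them, we reach a
relation $z_1^{a_1}\cdots z_m^{a_m}f=1$ with $f\in F$, $z_j\neq1$,
$a_j\notin\Z$, and no commuting neighbours.

If $m>0$, Lemma \ref{closure}(a) gives integer solutions $(n_j)$ converging to
$(a_j)$. As $a_j\notin\Z$, all the $|n_j|$ tend to infinity, contrary to the big
powers argument. So $m=0$ and $f=1$.
\end{proof}

Choosing arrows from one object to all the others, we may apply these lemmas to
connected groupoids with finitely generated free vertex groups. We next turn to
surfaces.

\begin{Lemma}\label{surface}
Let $Y$ be a finite connected complex containing a compact oriented surface $Q$
without closed components. Suppose that, up to homotopy relative to $Q$, it is
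obtained from $Q$ by attaching cells of dimension at most one. Take one base
point $x$, with boundary loop $u_x$, on each circle of $\partial Q$. Let
$(Y',Q')$ be another such pair. Then an isomorphism $\hP(Y')\to\hP(Y)$ sending
each $u_{x'}$ to $u_x$ takes $\hP(Q')$ onto $\hP(Q)$.
\end{Lemma}

\begin{proof}
The isomorphism matches the finite regular covers of $Y'$ and $Y$, together with
their fibres over the base points and their first homology groups modulo 2. The
circles over $\partial Q$ correspond to the orbits of the $u_x$ on the fibres,
so they and their homology classes are matched too.

Let $\widetilde Q$ be the preimage of $Q$ in such a cover $\widetilde Y$. By
hypothesis $H_1(\widetilde Q;\F_2)$ injects into $H_1(\widetilde Y;\F_2)$. So
the boundaries of the components of $\widetilde Q$ are the minimal non-empty
sets of these circles whose classes have sum zero. Hence the relation of lying
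in the same component of $\widetilde Q$ is preserved. Finally, an arrow belongs
to $\hP(Q)$ exactly when, in every such cover, its lifts join related points.
\end{proof}

Now let $(V,B)$ be a connected banded handlebody, and put $K_x=\pi_1(W,x)$. Call
an arrow $\gamma:x\to y$ of $\hP(V)$ {\em wide} if $\gamma\notin\hP(W)$ and the
group
\[ J(\gamma)=\ol{K_x}\cap\gamma\ol{K_y}\gamma^{-1} \]
is non-abelian. Equivalences preserve wide arrows.

To describe these arrows we use the characteristic pair theorem of Jaco and
Shalen \cite[Chapter V]{JcoShl}, which applies because $V$ is a Haken manifold
and $W$ is incompressible. We need the following part of it. There is a compact
submanifold $\mathcal X\subset V$ with $\pi_1$-injective components and with
$\mathcal X\cap\partial V$ in the interior of $W$. Each component is either
Seifert fibred, or an $I$-bundle meeting $\partial V$ exactly in its horizontal
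boundary. If $S$ is a compact connected surface of negative Euler
characteristic, every $\pi_1$-injective map
$(S\times I,S\times\partial I)\to(V,W)$ is homotopic, as a map of pairs, either
into $W$ or into $\mathcal X$. We call the components of the horizontal boundary
of an $I$-bundle its {\em sides}.

\begin{Lemma}\label{windows}
There is a collection of $I$-bundle components of $\mathcal X$ with non-abelian
fundamental groups, to be called windows, with the following property. The wide
arrows are exactly the products $k\sigma k'$, where $\sigma$ is a fibre of a
window and $k,k'$ are profinite paths in $W$. If $\sigma$ starts in the side
$\Phi$, then $J(k\sigma k')=k\,\ol{\pi_1\Phi}\,k^{-1}$.
\end{Lemma}

\begin{proof}
Let $\gamma:x\to y$ be wide. By Lemma \ref{closure}(c) we may assume that
$\gamma\in\Pi(V)$. By part (b), $J(\gamma)$ is then the closure of
$J=K_x\cap\gamma K_y\gamma^{-1}$. This is a non-abelian free group, finitely
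generated by Howson's theorem. Choose $S$ with $\pi_1S=J$. As $V$ is aspherical,
there is a map $(S\times I,S\times\partial I)\to(V,W)$ inducing the inclusion of
$J$ and sending one fibre to $\gamma$. It is not homotopic into $W$, since
$\gamma\notin\Pi(W)$. So it is homotopic into a component $X$ of $\mathcal X$.
As $\pi_1X$ is free and non-abelian, $X$ is an $I$-bundle.

The homotopy writes $\gamma$ as $k\sigma k'$, with $\sigma$ a path in $X$ that
has its ends on the horizontal boundary and is not homotopic into it. After
changing $k'$ we may take $\sigma$ to be a fibre. The homotopy also gives
$J\subset k(\pi_1\Phi)k^{-1}$, and the reverse inclusion follows by pushing
loops along the fibres. Define the windows to be the components that arise in
this way. The assertions for their other fibres follow by sliding and reversing
$\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
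We may assume that $V$ is connected. The plan is to make the sides of windows
into regions, to discard $\phi$ on the windows, and to show that elsewhere it
involves only profinite powers, which Lemma \ref{retract} can remove.

\medskip\noindent{\em Step 1: adding bands.}
Let $c$ be an oriented simple closed curve in a region $R$, with at least two
boundary circles on each side. Suppose that there is an oriented simple closed
curve $c'$ in $R'$ such that $\phi(c')$ is conjugate to $c$ in $\hP(R)$. The
class of $c$ in $H_1(R;\hZ)$ determines the boundary circles on its left, so $c$
and $c'$ divide the boundary circles in corresponding ways.

Thicken $c$ and $c'$ to new bands, with base points $y$ and $y'$ on their left
edges. Using a conjugating element, extend $\phi$ to the new base points so that
it still takes $\hP(R')$ onto $\hP(R)$, and sends $u_{y'},t_{y'}$ to $u_y,t_y$.
Lemma \ref{surface}, applied to each of the two new regions inside $R$, shows
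that the extension is an equivalence. It suffices to prove the theorem for it.

This operation lowers the sum over the regions of $\max(b-3,0)$, where $b$ is
the number of boundary circles. So we may assume that no such pair $c,c'$
exists. This assumption is symmetric in $V$ and $V'$.

\medskip\noindent{\em Step 2: the sides of windows are regions.}
Let $\Phi\subset R$ be a side of a window. By Lemma \ref{windows}, there is a
side $\Phi'\subset R'$ of a window of $V'$ such that $\phi$, followed by a
conjugation in $\hP(R)$, takes $\ol{\pi_1\Phi'}$ onto $\ol{\pi_1\Phi}$.

Since $R$ is planar, each boundary circle $c_j$ of $\Phi$ cuts off a piece of
$R$ away from $\Phi$. This piece is not a disc, so it contains a boundary circle
$b_j$ of $R$. Cap off all the boundary circles of $R$ other than the chosen
$b_j$, and the corresponding circles of $R'$, to get $R_\circ$ and $R'_\circ$.
Then $\phi$ induces an isomorphism
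$\widehat{\pi_1R'_\circ}\to\widehat{\pi_1R_\circ}$, and $\Phi\subset R_\circ$ is
a homotopy equivalence. It follows that $\Phi'\subset R'_\circ$ induces an
isomorphism on $H_1(\,\cdot\,;\hZ)$. So no boundary circle of $\Phi'$ bounds a
disc in $R'_\circ$, and $\Phi'$ and $R'_\circ$ have equally many boundary
circles. Hence each $b'_j$ is parallel in $R'_\circ$ to a boundary circle $c'_j$
of $\Phi'$.

Orient all these circles as boundaries. Then $\phi(c'_j)$ and $c_j$, regarded as
elements of $\ol{\pi_1\Phi}$, have conjugate images under the isomorphism
$\ol{\pi_1\Phi}\to\widehat{\pi_1R_\circ}$. They are therefore conjugate. The side
of $c_j$ containing $\Phi$ has at least two boundary circles of $R$, because
$\pi_1\Phi$ is non-abelian. By Step 1, the piece cut off by $c_j$ is an annulus.
After an isotopy of the windows we may thus assume that each of their sides is a
whole region, and likewise in $V'$.

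\medskip\noindent{\em Step 3: the other regions.}
Let $\mathcal E$ be the abstract subgroupoid of $\hP(W)$ generated by $\Pi(W)$
and the $\hZ$-powers of its loops. Let $R'$ be a region that is not a side of a
window. No wide arrow starts in $R'$, and hence none starts in $R$. We claim that
$\phi(\Pi(R'))\subset\mathcal E$.

Let $\widetilde V$ be the universal cover of $V'$, let $\widetilde R$ be a
component of the preimage of $R'$, and let $C$ be the closure of
$\partial\widetilde V\setminus\widetilde R$. We first show that $C$ is connected.
As $R'$ is compact and $\pi_1$-injective, the inclusion
$\widetilde R\subset\widetilde V$ is, up to proper homotopy equivalence, the
inclusion of a subtree in a tree. So $H^1_c(\widetilde V)\to H^1_c(\widetilde R)$
is onto, and hence so is $H^1_c(\partial\widetilde V)\to H^1_c(\widetilde R)$. By
Poincar\'e duality and excision, the latter map is
$H_1(\partial\widetilde V)\to H_1(\partial\widetilde V,C)$. Therefore $H_0(C)$
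injects into $H_0(\partial\widetilde V)=\Z$, as required.

Let $w_1$ be an arrow of $\Pi(R')$. To prove that $\phi(w_1)\in\mathcal E$, we
may multiply $w_1$ by powers of boundary loops, and may assume that it is not
itself such a power. Its lift to $\widetilde R$ then joins two different boundary
lines. Closing it up through $C$ gives a relation
\[ w_1t_1w_2t_2\cdots w_mt_m=1\quad\mbox{in }\Pi(V'). \]
Here each $t_j$ is one of the chosen arcs across a band, and $w_2,\dots,w_m$
lift to paths in lifted regions other than $\widetilde R$. Thus
$w_1t_1\cdots w_{j-1}t_{j-1}\notin\Pi(W')$ for $2\leq j\leq m$. By Hall's theorem
these partial products are not in $\hP(W')$ either.

Apply $\phi$ to the relation, and use Lemma \ref{closure}(a) to approximate
$(\phi(w_j))$ by solutions $(v_j)$ in $\Pi(W)$. For close approximations the
partial products remain outside the closed set $\hP(W)$. They start in $R$, so
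they are not wide, and the intersections in Lemma \ref{polygon} are cyclic. Up
to a fixed arrow of $\Pi(R)$, each such $v_1$ is therefore a product of $l$
powers of elements of a fixed finite set $Z$. The products of $l$ profinite
powers of elements of $Z$ form a compact subset of $\mathcal E$. Passing to the
limit gives $\phi(w_1)\in\mathcal E$.

\medskip\noindent{\em Step 4: the windows.}
The vertical annuli of a window $X$ pair off the boundary circles of its sides,
and so give an involution $x\mapsto x^*$ of its base points. Choose arcs $s_x$
across these annuli from $x$ to $x^*$, with $s_{x^*}=s_x^{-1}$. Then
$s_xu_{x^*}s_x^{-1}=u_x^{-1}$. By Lemma \ref{windows} and Step 2, every wide
arrow $x\to y$ has both ends in one window, and has the form $ks_{y^*}$ with
$k\in\hP(W)$.

Let $x'$ be a base point of a window $X'$ of $V'$, and write the wide arrow
$\phi(s_{x'})$ in this form. The relation above gives $ku_{y^*}k^{-1}=u_x$. The
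region of $x$ has at least three boundary circles, and these have distinct
homology classes. So $y^*=x$, and $k$ commutes with $u_x$. As $u_x$ belongs to a
basis of $K_x$, Lemma \ref{closure}(c), applied to $\langle u_x\rangle$ in $K_x$,
shows that $k$ is a profinite power of $u_x$. Thus $\phi$ matches $X'$ with a
window $X$, respecting the sides and the involutions, and
\[ \phi(s_{x'})=u_x^{a_x}s_x\quad\mbox{for some } a_x\in\hZ . \]

There is a homeomorphism of $I$-bundles $h:X'\to X$ taking each $x'$ to $x$.
Indeed, if there are two sides, the bundles are products over planar surfaces,
and any bijection of boundary circles can be realised. If there is one side, it
is a sphere with antipodal pairs of holes, and any two labelled configurations
of equally many such pairs are equivariantly isotopic. Define
\[ \theta:\Pi(X')\to\hP(X),\qquad
 \theta(\gamma)=u_x^{n_x}\,h(\gamma)\,u_y^{-n_y}\quad\mbox{for }\gamma:x'\to y', \]
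with $n_x\in\hZ$. Since $h(s_{x'})$ is $s_x$ up to an integer power of $u_x$, we
can choose the sums $n_x+n_{x^*}$ so that $\theta(s_{x'})=\phi(s_{x'})$. Then
$\theta$ agrees with $\phi$ on the vertical annuli, and it maps paths in the
sides of $X'$ into $\mathcal E$.

By van Kampen's theorem, there is a functor $\phi_1:\Pi(V')\to\hP(V)$ equal to
the corresponding $\theta$ on each window and to $\phi$ on the closure of their
complement. It sends $u_{x'},t_{x'}$ to $u_x,t_x$. By Step 3 it maps all of
$\Pi(W')$ into $\mathcal E$.

\medskip\noindent{\em Step 5: the homeomorphism.}
The groupoid $\Pi(W')$ is finitely generated, and together with the $t_{x'}$ it
generates $\Pi(V')$. Write the images under $\phi_1$ of its generators as words
in the generators of $\mathcal E$, and let $\Lambda$ be generated by 1 and the
exponents that occur. Composing $\phi_1$ with the retraction of Lemma
\ref{retract} gives a functor
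\[ \psi:\Pi(V')\to\Pi(V),\quad \psi(u_{x'})=u_x,\quad\psi(t_{x'})=t_x,\quad
 \psi(\Pi(W'))\subset\Pi(W). \]

Realise $\psi$ by a map $f:\partial V'\to\partial V$ that is a homeomorphism on
each band and maps each region $R'$ to $R$. The map $R'\to R$ is a homeomorphism
on the boundary, so it has degree one and is surjective on $\pi_1$. The two
groups are free of the same rank, so it is injective on $\pi_1$ as well. By
Nielsen's theorem \cite[Theorem 13.1]{Hmp}, it is homotopic relative to the
boundary to a homeomorphism. We may therefore take $f$ to be a homeomorphism.

Since $\psi$ is defined on $\Pi(V')$, the map $f$ sends the boundaries of a
system of meridian discs of $V'$ to curves that are null-homotopic in $V$. By
Dehn's lemma these curves bound disjoint discs, which cut $V$ into a ball. So $f$
extends over the discs and then over the ball, giving the required
homeomorphism.
\end{proof}

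\end{document}
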